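\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\IP{{\mathbb P}}\def\IR{{\mathbb R}}\def\IZ{{\mathbb Z}}
\def\IT{{\mathbb T}}\def\IB{{\mathbb B}}
\def\cC{{\cal C}}\def\cD{{\cal D}}\def\cE{{\cal E}}\def\cV{{\cal V}}
\def\cW{{\cal W}}\def\cZ{{\cal Z}}\def\cB{{\cal B}}
\def\ve{\varepsilon}\def\wt{\widetilde}\def\ov{\overline}
\def\capa{{\rm cap}}\def\Per{{\rm Per}}

\begin{document}

\title{Secluded droplets and large deviations for the giant\\ vacant component of random walk on a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We run simple random walk on $(\IZ/N\IZ)^d$, $d\ge3$, up to time $uN^d$ and study the largest connected component of the vacant set. We find the exact exponential rate, at speed $N^{d-2}$, of the upper tail of its volume for all $u>0$, and of the lower tail in the whole percolative regime. The lower tail is governed by an optimal partition problem for the Dirichlet energy. We deduce that a sufficiently large deficit of volume drives the local level up to the critical value $u_*$ and creates macroscopic droplets, which are secluded from the largest component and carry giant components of their own. When $u$ is small and the missing fraction is not too large, there is one such droplet and it is close to a Euclidean ball. No assumption on the behavior of the percolation function near $u_*$ is made.
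\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This article is about the large deviations of the giant component in the vacant set of a random walk, and about the droplets that they create. In \cite{SzC1}, Sznitman studied a variational problem for the cost of an excess of sites that random interlacements disconnect from infinity. He showed that the minimizers stay below the critical level when the excess is small. He asked whether a large excess makes them reach that level, which would point to droplets secluded from the infinite cluster, comparable to the Wulff droplets of \cite{Bod,Cerf}. We take up this question for the model from which random interlacements arose, the random walk on a torus \cite{BS}. We compute the exact rates of deviation of the giant component, and prove that secluded droplets do form, in every dimension $d\ge3$ and at every percolative level. At low levels we identify their shape. The original question on $\IZ^d$ is not settled here, see Remark \ref{rem:final}.

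Let us give the precise statements. Let $\cV^v$ be the vacant set of random interlacements on $\IZ^d$ at level $v\ge0$, and
\begin{equation}
\theta(v)=\IP[\,0\mbox{ lies in an infinite cluster of }\cV^v\,],
\end{equation}
so that $1-\theta$ is the function $\theta_0$ of \cite{SzC1}. We set $\theta(v)=1$ for $v<0$. The function $\theta$ is non-increasing and left-continuous. There is $u_*\in(0,\infty)$ such that $\theta$ is positive on $[0,u_*)$ and vanishes on $(u_*,\infty)$, see \cite{Sz10,SS}. By Theorem 1 of \cite{SzC1} and Theorem 1.1 of \cite{GRS},
\begin{equation}\label{C1}
\mbox{$\theta$ is $C^1$ on $[0,u_*)$.}
\end{equation}
We allow for a jump at $u_*$, and write $b_*=\sqrt{u_*}$.

Let $X$ be the continuous-time simple random walk with unit jump rate on $\IT_N=(\IZ/N\IZ)^d$, and $P$ its law when $X_0$ is uniform. Given $u>0$, we write
\[
\cV_N=\IT_N\setminus\{X_s;\ 0\le s\le uN^d\},
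\]
and denote by $\cC_1,\cC_2,\dots$ the connected components of $\cV_N$, ranked by decreasing size and completed by empty sets.

The rates are expressed by variational problems on $\IT=(\IR/\IZ)^d$. A \emph{profile} is a non-negative $f\in H^1(\IT)$. One should think of $f^2(x/N)$ as the local level of the walk near $x$. We set
\[
\cD(f)=\frac1{2d}\int_\IT|\nabla f|^2\,dz,\qquad \psi_f=(b_*-f)_+.
\]
A \emph{partition for $f$} is a sequence $(\Omega_i)_{i\ge1}$ of disjoint, possibly empty, Borel sets, called \emph{cells}, such that
\begin{equation}\label{partition}
\mbox{$\bigcup_i\Omega_i=\{f<b_*\}$ up to a null set, and $\psi_f1_{\Omega_i}\in H^1(\IT)$ for all $i$.}
\end{equation}
The second condition says that $f$ must climb to $b_*$ between distinct cells. The \emph{mass} of $\Omega_i$ is $m_i=\int_{\Omega_i}\theta(f^2)\,dz$. We define
\begin{align}
I^-_{u,\nu}&=\inf\Big\{\cD(f);\ \int_\IT f^2dz=u,\ \mbox{$f$ has a partition with $m_i\le\nu$ for all $i$}\Big\},\label{Iminus}\\
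I^+_{u,\nu}&=\inf\Big\{\cD(f);\ \int_\IT f^2dz=u,\ \int_\IT\theta(f^2)\,dz\ge\nu\Big\}.\label{Iplus}
\end{align}

\begin{theorem}\label{thm:ld}
Let $d\ge3$. For $0<u<u_*$ and $0<\nu<\theta(u)$,
\begin{equation}\label{lower}
\lim_N\frac1{N^{d-2}}\log P\big[\,|\cC_1|\le\nu N^d\,\big]=-I^-_{u,\nu}.
\end{equation}
For $u>0$ and $\theta(u)<\nu<1$,
\begin{equation}\label{upper}
\lim_N\frac1{N^{d-2}}\log P\big[\,|\cC_1|\ge\nu N^d\,\big]=-I^+_{u,\nu}.
\end{equation}
In both cases the infimum is attained, positive and finite.
\end{theorem}

Conditionally on the event in (\ref{lower}), the macroscopic components follow the cells of a minimizer of (\ref{Iminus}), see Proposition \ref{prop:typical}. To describe when several cells are present, set $\ov\theta=\theta\,1_{[0,u_*)}$, and let $\check\theta$ be the largest convex function on $[0,\infty)$ that lies below $\ov\theta$. For $w<u_*$ one has $\ov\theta(v)\ge\theta(w)(1-v/w)$ for all $v\ge0$. Hence $0<\check\theta\le\theta$ on $[0,u_*)$.

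\begin{theorem}\label{thm:drop}
Let $d\ge3$, $0<u<u_*$, $k\ge1$ and $0<\nu<\check\theta(u)/k$. Every minimizer of (\ref{Iminus}) has at least $k+1$ cells of positive mass and satisfies ${\rm ess\,sup}\,f=\sqrt{u_*}$. There is $c>0$ such that
\begin{equation}\label{second}
\lim_NP\big[\,|\cC_{k+1}|\ge cN^d\ \big|\ |\cC_1|\le\nu N^d\,\big]=1.
\end{equation}
Moreover, $\nu^{2/d}I^-_{u,\nu}$ stays bounded away from $0$ and $\infty$ as $\nu\to0$.
\end{theorem}

Our last result identifies the droplet at low levels. Let $\sigma(m)$ be the surface area of a Euclidean ball of volume $m$. For $\IB\subseteq\IT$ we write $\IB_N=\{x\in\IT_N;\ x/N\in\IB\}$.

\begin{theorem}\label{thm:wulff}
For $d\ge3$ there is $m_*(d)>0$ such that for $0<m\le m_*$,
\begin{equation}\label{tension}
\lim_{u\to0}\,u\,I^-_{u,1-m}=\frac{u_*^2}{2d}\,\sigma(m)^2.
\end{equation}
Further, let $\ve>0$ and let $u$ be small enough, depending on $d,m,\ve$. Conditionally on $|\cC_1|\le(1-m)N^d$, with probability tending to $1$ as $N\to\infty$, there is a Euclidean ball $\IB\subseteq\IT$ of volume $m$ such that
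\begin{equation}\label{ball}
|\cC_2\,\triangle\,\IB_N|+|\cC_1\,\triangle\,(\IT_N\setminus\IB_N)|\le\ve N^d.
\end{equation}
\end{theorem}

The giant component on the torus was constructed for small $u$ in \cite{BS,TW}. It was shown in \cite{DGRST} that for all $u<u_*$ its density is at least $\theta(u)-o(1)$. To our knowledge, no exact rate of deviation was known. For random interlacements, the lower bound of \cite{SzBulk,SzC1} and the upper bounds of \cite{SzExc,SzBub}, combined with \cite{DGRST}, give the rate for an excess of sites disconnected from the boundary of a box. That variational problem involves a single function and no partition. In \cite{SzHole} a macroscopic hole is imposed by the conditioning, and its spherical shape comes from a capacity inequality. In Theorem \ref{thm:wulff} only the volume of the largest component is prescribed, and the ball arises as a minimizer of the perimeter.

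The new feature on the torus is the conservation of time, $\int f^2=u$, which also underlies the Swiss cheese picture of \cite{BBH}. The walk cannot raise its level everywhere. When the deficit is large, it has to build walls.

The main obstacle to upper bounds of this kind is that a thin and perforated interface of high level, invisible on the macroscopic scale, may cut the vacant set. In \cite{NS,SzBub} it is overcome with solidification estimates and the method of enlargement of obstacles. We use instead a two-block estimate in the spirit of \cite{GPV}, strengthened so that it holds at once for \emph{all} the boxes of a column, in most columns (Proposition \ref{prop:col}). On most lines, the local level then converges uniformly. This rules out invisible interfaces, and (\ref{partition}) follows by slicing.

Several other ingredients are borrowed. Our mesoscopic scale and our use of the soft local times of \cite{PT} follow \cite{Sz17}. The change of measure is of the type used in \cite{LS,Li}. The way we separate the supports of cells is familiar from optimal partition problems \cite{CTV}, and the limit $u\to0$ is a variant of Modica's argument \cite{Mod}.

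Section 1 describes the vacant set in mesoscopic boxes. Section 2 contains the column estimate and the upper bounds, Section 3 the lower bounds, and Section 4 the results on droplets. The letters $c,c'$ denote positive constants that may change from line to line. They may depend on $d$ and on the data held fixed in an argument, but never on $N$, nor on a parameter that is being sent to $0$ or $\infty$.

\section{Regular boxes}

In this section we show that, outside an event of negligible probability, the vacant set in all but a few mesoscopic boxes is described by the time that the walk spends there. This is Proposition \ref{prop:reg}. Throughout, $u>0$ is arbitrary and $t=uN^d$.

We write $\Lambda(x,r)$ for the sup-norm ball, $\partial\Lambda(x,r)$ for its inner boundary, and $\capa(D)$ and $\ov e_D$ for the capacity and the normalized equilibrium measure of a finite $D\subseteq\IZ^d$. We use three facts on $\cV^v$, with constants depending on $v$. The first is Theorem 1.2 i) of \cite{DGRST}, and the other two are contained in Theorem 1.1 of \cite{GRS}:
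\begin{align}
&\mbox{if $v>u_*$, then }\IP[0\leftrightarrow\partial\Lambda(0,r)]\le c'e^{-r^c};\label{F1}\\
&\mbox{if $v<u_*$, then }\IP[0\leftrightarrow\partial\Lambda(0,r),\ 0\not\leftrightarrow\infty]\le c'e^{-r^c};\label{F2}\\
&\mbox{if $v<u_*$, then with probability at least $1-c'e^{-r^c}$ all clusters of}\label{F3}\\
&\mbox{$\cV^v\cap\Lambda(0,r)$ of diameter at least $r/10$ are connected in $\cV^v\cap\Lambda(0,2r)$.}\nonumber
\end{align}

We introduce the scales
\[
n=\big\lfloor N^{\frac{d-2}{d-1}}/\log N\big\rfloor,\qquad L=\lceil N/n\rceil,\qquad R=\lceil L^{1/(4d)}\rceil.
\]
The choice of $n$ ensures that
\begin{equation}\label{scales}
n^{d-1}\log N\ll N^{d-2}\ll n^{d-1}L^\gamma\quad\mbox{for every $\gamma>0$.}
\end{equation}
We cut $\IT$ into the cubes $Q_a=n^{-1}(a+[0,1)^d)$, $a\in(\IZ/n\IZ)^d$, and $\IT_N$ into the \emph{boxes} $B_a=\{x;\ x/N\in Q_a\}$, whose sides have $L-1$ or $L$ sites. For a box $B$, we denote by $B^*$ the collection formed by $B$ and its $2d$ neighbors. We fix a site $x_B\in B$ and set $D_B=\Lambda(x_B,6L)$. Balls of radius $O(L)$ in $\IT_N$ are identified with balls of $\IZ^d$. The \emph{level} of $B$ is
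\[
v_B=\frac1{|B|}\sum_{x\in B}\ell(x),\qquad\mbox{where }\ell(x)=\int_0^t1\{X_s=x\}\,ds.
\]
A site $x$ is \emph{long} for a set $\cW$ (by default $\cW=\cV_N$) if it is connected in $\cW$ to $\partial\Lambda(x,R)$. A component with more than $(2R+1)^d$ sites consists of long sites.

For $0<\eta<1$, a box $B$ is \emph{$\eta$-regular} if the following three conditions hold.
\begin{itemize}
\item[(R1)] If $v_B\le u_*-\eta$, some component of $\cV_N$ has at least $(\theta(v_B+\eta)-\eta)|B'|$ sites in each $B'\in B^*$.
\item[(R2)] Each $B'\in B^*$ has at most $(\theta(v_B-\eta)+\eta)|B'|$ long sites.
\item[(R3)] If $v_B\ge u_*+\eta$, then $B$ has no long site.
\end{itemize}
These conditions become weaker as $\eta$ increases.

\begin{proposition}\label{prop:reg}
For $0<\eta<1$ and $\kappa>0$,
\[
\lim_N\frac1{N^{d-2}}\log P\big[\mbox{at least $\kappa n^{d-1}$ boxes are not $\eta$-regular}\big]=-\infty.
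\]
\end{proposition}

We need two lemmas. The first concerns random interlacements.

\begin{lemma}\label{lem:ri}
Let $v\ge0$, $\eta>0$. For large $N$ and any box $B$, the following holds for $\cV^v$ with probability at least $1-e^{-L^c}$. In each $B'\in B^*$ the proportion of long sites is within $\eta$ of $\theta(v)$. If $v<u_*$, all the long sites of these boxes lie in one component of $\cV^v\cap D_B$. If $v>u_*$, these boxes have no long site.
\end{lemma}

\begin{proof}
The last claim follows from (\ref{F1}) and a union bound. For the second, (\ref{F2}) shows that, with the required probability, all long sites in question lie in an infinite cluster. Their clusters in $\cV^v\cap\Lambda(x_B,3L)$ then have diameter at least $L$, and (\ref{F3}) applies with $r=3L$.

Let $F$ be the number of long sites in $B'$. Since $R\to\infty$, its mean is $(\theta(v)+o(1))|B'|$. It is a function of the trajectories that enter $D_B$, which form a Poisson process of total intensity $\mu\le cL^{d-2}$. From any starting point, the mean time spent by the walk in $D_B$ is at most $cL^2$. By the Markov property, a trajectory therefore visits more than $L^{17/8}$ sites of $D_B$ with probability at most $c'e^{-cL^{1/8}}$.

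We discard such trajectories. This alters $F$ with probability at most $e^{-L^c}$, and its mean by $o(1)$. Adding one of the remaining trajectories changes $F$ by at most $\beta=cR^dL^{17/8}\le c'L^{19/8}$. The Poisson concentration inequality (Proposition 3.1 of \cite{Wu}) bounds the probability of a deviation $s$ from the mean by $2\exp\{-cs^2/(\mu\beta^2+s\beta)\}$. For $s=\eta|B'|/2$ this is at most $2e^{-cL^{1/4}}$.
\end{proof}

The second lemma covers a class of chains that includes the tilted walks of Section 3.

\begin{lemma}\label{lem:couple}
Given $0<\eta<1$, there is $K$ such that the following holds for large $N$. Let $\cB$ be a collection of boxes for which the balls $U_B=\Lambda(x_B,KL)$ are at mutual distance at least $2$. Let $X$ be an irreducible nearest-neighbor Markov chain on $\IT_N$ that has the jump rates of simple random walk at all sites of these balls. On an enlarged space there are independent events $G_B$, $B\in\cB$, each of probability at least $1-e^{-L^c}$, such that $B$ is $\eta$-regular on $G_B\cap\{X_0,X_t\notin U_B\}$.
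\end{lemma}

\begin{proof}
Set $\ve=\eta/5$ and $\delta=\ve/(6(u_*+3))$. We write $D,U$ for $D_B,U_B$. An \emph{excursion} is a piece of trajectory that runs from an entrance in $D$ to the next exit from $U$.

\smallskip\noindent\emph{Step 1: entrance laws.} Start $X$ outside all the balls, and condition on $D$ being the first of the sets $D_{B'}$, $B'\in\cB$, that it enters. We claim that for large $K$ the law of the entrance point has a density in $[1-\delta,1+\delta]$ with respect to $\ov e_D$.

Consider simple random walk on $\IZ^d$, started at distance at least $\sqrt KL$ from $x_B$ and conditioned to hit $D$. Its entrance law has density $1+o(1)$ as $K\to\infty$, uniformly in $L$, see Theorem 2.1.3 of \cite{Law} or Section 1 of \cite{Sz17}. From a site $w\in S=\partial\Lambda(x_B,\lceil\sqrt KL\rceil)$, the walk hits $D$ with probability at least $cK^{(2-d)/2}$. It first does so after leaving $U$ with probability at most $cK^{2-d}$, and the entrance law on this event again has density $1+o(1)$. By subtraction, the same is true of the entrance law on the event that $D$ is hit before leaving $U$. The claim follows on summing over the successive visits of $X$ to $S$ that are separated by exits from $U$.

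\smallskip\noindent\emph{Step 2: soft local times.} Let $q$ be the law of an excursion started from $\ov e_D$. To each $B\in\cB$ attach an independent Poisson process of marked excursions, with intensity $\capa(D)\,q\otimes da$, $a>0$. Let $\cZ^a$ be the set of excursions with mark at most $a$.

The soft local time construction (Section 4 of \cite{PT}) generates from such a process a sequence of excursions with prescribed conditional densities $h_1,h_2,\dots$ relative to $q$. The first $k$ of them are the points below the graph of $\xi_1h_1+\dots+\xi_kh_k$, for suitable $\xi_i>0$, and the part of the process above the graph is again Poisson and independent of the past.

We build $X$ in this way, from its first visit to the complement of the balls onwards. At each stage we sample the next box to be entered, then the excursion from the process of that box, and then the connecting path given its endpoint. By Step 1, $|h_i-1|\le\delta$. Hence, for each box and each $k\ge0$, there is $s\ge0$ with
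\begin{equation}\label{sandwich}
\cZ^s\subseteq\{\mbox{first $k$ excursions}\}\subseteq\cZ^{(1+3\delta)s}.
\end{equation}

\noindent\emph{Step 3: the events $G_B$.} Let $\cW^a$ be the set of sites of $D$ not visited by $\cZ^a$, with $\cW^a=D$ for $a\le0$. Let $\lambda(a)|B|$ be the total time spent by $\cZ^a$ in $B$. We define $G_B$ as the event that for all $a$ in $A=\ve\IZ\cap[0,u_*+2]$:
\begin{itemize}
\item[i)] $|\lambda(a)-a|\le\ve$;
\item[ii)] each $B'\in B^*$ has at most $(\theta(a-\ve)+\eta)|B'|$ long sites for $\cW^a$, and none if $a-\ve>u_*$;
\item[iii)] if $a+\ve<u_*$, some component of $\cW^a$ has at least $(\theta(a+\ve)-\eta)|B'|$ sites in each $B'\in B^*$.
\end{itemize}
The variable $\lambda(a)$ is compound Poisson with mean $a(1-O(K^{2-d}))$. It has $O(L^{d-2})$ terms on average, with exponential tails on the scale $L^{2-d}$. So for large $K$, i) fails with probability at most $c'e^{-cL^{d-2}}$.

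The excursions of random interlacements, ordered by label and then by time, also have conditional densities in $[1-\delta,1+\delta]$. They can thus be coupled with $\cZ$ so that (\ref{sandwich}) holds. A trajectory that leaves $U$ returns to $D$ with probability $O(K^{2-d})$. For large $K$ and fixed $v\le u_*+3$, the number of excursions at level $v$ is therefore within $\frac\ve4\capa(D)$ of $v\,\capa(D)$, except with probability $c'e^{-cL^{d-2}}$. We compare this with the Poisson counts $|\cZ^{v\pm\ve/2}|$ in (\ref{sandwich}). With a similar probability,
\[
\cW^{v+\ve}\subseteq\cV^v\cap D\subseteq\cW^{v-\ve}.
\]
Conditions ii) and iii) are monotone in $\cW^a$. Lemma \ref{lem:ri}, applied with $v=a\mp\ve$, now shows that $G_B$ has probability at least $1-e^{-L^c}$.

\smallskip\noindent\emph{Step 4: regularity.} If $X_0,X_t\notin U$, the trace of the chain in $D$ up to time $t$ is that of its first $k$ excursions, for some $k$. With $s$ as in (\ref{sandwich}),
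\[
\lambda(s)\le v_B\le\lambda((1+3\delta)s),\qquad \cW^{(1+3\delta)s}\subseteq\cV_N\cap D\subseteq\cW^s.
\]
Assume that $G_B$ occurs. If $v_B\le u_*-\eta$, pick $a\in A\cap(v_B+\ve,v_B+2\ve]$. By i), $s<a$, so $(1+3\delta)s\le a+\ve$. Then iii) at $a+\ve$ gives (R1).

Next let $w=v_B\wedge(u_*+1)$. If $w\le\eta$, (R2) and (R3) are trivial. Otherwise pick $a\in A\cap[w-2\ve,w-\ve)$. By i), $(1+3\delta)s>a$, so $s\ge a-\ve$. Then ii) at $a-\ve$ gives (R2) and (R3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
Split the boxes into at most $cK^d$ collections to which Lemma \ref{lem:couple} applies. At most $cK^d$ balls $U_B$ contain $X_0$ or $X_t$. So on the event in question, at least $k=\lceil c\kappa n^{d-1}\rceil$ of the events $G_B$ fail in one of the collections. This has probability at most $c'(n^de^{-L^c})^k$, and (\ref{scales}) concludes the proof.
\end{proof}

\section{Columns, partitions and the upper bounds}

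We now show that any event of cost $O(N^{d-2})$ contains trajectories whose levels converge uniformly on most lines (Lemma \ref{lem:extract}). Along such trajectories the components converge to a partition (Proposition \ref{prop:part}). The upper bounds in Theorem \ref{thm:ld} follow at the end of the section.

For $\phi$ on $\IT_N$, let $\cE(\phi)=\frac1{2d}\sum(\phi(x)-\phi(y))^2$, the sum being over edges. The Feynman--Kac formula and the spectral theorem give, for any function $W$ on $\IT_N$,
\begin{equation}\label{FK}
\log E\Big[\exp\sum_xW(x)\ell(x)\Big]\le\sup\Big\{\sum_xW(x)\phi(x)^2-\cE(\phi);\ \sum_x\phi(x)^2=t\Big\}.
\end{equation}
A standard consequence is the Donsker--Varadhan bound for $\rho_N=N^{-d}\sum_x\ell(x)\delta_{x/N}$, cf.~\cite{GKS}. If $F$ is a weakly closed set of measures of mass $u$ on $\IT$, then
\begin{equation}\label{DV}
\limsup_NN^{2-d}\log P[\rho_N\in F]\le-\inf\{\cD(f);\ f\mbox{ a profile with }f^2dz\in F\}.
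\end{equation}
Indeed, take $W=N^{-2}w(\cdot/N)$ with $w$ continuous. By multilinear interpolation and Rellich's theorem, the right side of (\ref{FK}) is at most $N^{d-2}(\sup\{\int wf^2-\cD(f);\ \int f^2=u\}+o(1))$. The map $f^2dz\mapsto\cD(f)$, extended by $+\infty$, is convex and lower semicontinuous on the compact set of measures of mass $u$. So (\ref{DV}) follows from Theorem 4.5.3 and Lemma 4.5.8 of \cite{DZ}.

Let $v_N$ be the function on $\IT$ equal to $v_{B_a}$ on $Q_a$. For $0<r<\frac12$, let $v_N^r(z)$ be the average of $v_N(z+k/n)$ over $k\in\IZ^d$ with $|k|_\infty\le rn$. For $1\le j\le d$ we define
\[
\|w\|_j=\int_\IT\ \sup_{s\in\IR}|w(z+se_j)|\,dz.
\]
If $w$ is constant on each $Q_a$, then $\|w\|_j$ is the average, over the $n^{d-1}$ columns of cubes in direction $e_j$, of the maximum of $|w|$ in the column.

\begin{proposition}\label{prop:col}
For $\kappa>0$ and $1\le j\le d$,
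\[
\lim_{r\to0}\limsup_N\frac1{N^{d-2}}\log P\big[\,\|v_N-v_N^r\|_j\ge\kappa\,\big]=-\infty.
\]
\end{proposition}

\begin{proof}
For $h$ on $(\IZ/n\IZ)^d$, viewed as a function that is constant on cubes, write $\|h\|_{L^2}^2=n^{-d}\sum h_a^2$ and $\cE_n(h)=n^{2-d}\sum(h_a-h_{a'})^2$, the last sum being over edges. In each column, the maximum of $h^2$ is at most its average plus its total variation. By the Cauchy--Schwarz inequality,
\begin{equation}\label{trace}
\|h^2\|_j\le\|h\|_{L^2}^2+2\|h\|_{L^2}\,\cE_n(h)^{1/2}.
\end{equation}
Let $\alpha\ge0$, and let $\alpha'$ be its translate by $k$, where $|k|_\infty\le rn$. Then $h=\alpha-\alpha'$ satisfies $\|h\|_{L^2}\le dr\,\cE_n(\alpha)^{1/2}$ and $\cE_n(h)\le4\cE_n(\alpha)$. So (\ref{trace}) yields $\|h^2\|_j\le cr\,\cE_n(\alpha)$. It also yields $\|\alpha^2\|_j\le2(\|\alpha\|_{L^2}^2+\cE_n(\alpha))$. Since $\alpha^2-\alpha'^2=h(\alpha+\alpha')$, we find
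\begin{equation}\label{key}
\|\alpha^2-\alpha'^2\|_j\le c\sqrt r\,\big(\|\alpha\|_{L^2}^2+\cE_n(\alpha)\big).
\end{equation}

Given $\phi$ with $\sum\phi^2=t$, let $\alpha_a^2$ be the average of $\phi^2$ over $B_a$. Then $\|\alpha\|_{L^2}^2\le2u$ for large $N$. If $\ov\phi$ is the average of $\phi$ over two neighboring boxes $B_a$ and $B_{a'}$, then $|\alpha_a-|\ov\phi||^2\le|B_a|^{-1}\sum_{B_a}(\phi-\ov\phi)^2$, and likewise for $a'$. The Poincar\'e inequality on $B_a\cup B_{a'}$ thus gives $\cE_n(\alpha)\le cN^{2-d}\cE(\phi)$.

Now choose one cube and one sign in each column. Let $\Gamma(\ell)$ be the average over the columns of the value of $v_N-v_N^r$ on the chosen cube, multiplied by the chosen sign. This is a linear function of $\ell$, and $\|v_N-v_N^r\|_j$ is its maximum over all choices. Averaging (\ref{key}) over $k$, we obtain $c_0=c_0(d)$ such that
\[
\Gamma(\phi^2)\le c_0\sqrt r\,\big(u+N^{2-d}\cE(\phi)\big).
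\]
By (\ref{FK}), the expectation of $\exp\{N^{d-2}\Gamma(\ell)/(c_0\sqrt r)\}$ is at most $e^{uN^{d-2}}$. Hence
\[
P[\Gamma(\ell)\ge\kappa]\le\exp\Big\{-\Big(\frac\kappa{c_0\sqrt r}-u\Big)N^{d-2}\Big\}.
\]
There are $(2n)^{n^{d-1}}$ choices, which is $e^{o(N^{d-2})}$ by (\ref{scales}). The claim follows.
\end{proof}

We always represent a profile by a function that is absolutely continuous on almost every line parallel to a coordinate axis. Write $w^r$ for the average of $w$ over cubes of sup-norm radius $r$. The proof of (\ref{key}), with integrals in place of sums, gives
\begin{equation}\label{keycont}
\|f^2-(f^2)^r\|_j\le c\sqrt r\,\|f\|^2_{H^1}.
\end{equation}

Consider trajectories $\omega_N$ of duration $uN^d$ on $\IT_N$, with $N$ running through an infinite set. We call this sequence \emph{tame with profile $f$} if $\|v_N-f^2\|_j\to0$ for all $j$ and if, for every $\eta$, the number of boxes that are not $\eta$-regular is $o(n^{d-1})$. In that case $\int f^2=u$.

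\begin{lemma}\label{lem:extract}
Let $M<\infty$, and let $A_N$ be events with $\limsup N^{2-d}\log P[A_N]\ge-M$. Then there is a tame sequence $\omega_N\in A_N$ whose profile satisfies $\cD(f)\le M$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:col}, pick $r_l\downarrow0$ such that the events $\{\|v_N-v_N^{r_l}\|_j\ge1/l\}$ have exponential rate, at speed $N^{d-2}$, smaller than $-M$. Let $F_M$ be the compact set of measures $f^2dz$ of mass $u$ with $\cD(f)\le M$, and fix a metric for weak convergence. For $k\ge2$, consider the following events:
\begin{itemize}
\item $\|v_N-v_N^{r_l}\|_j\ge1/l$ for some $j$ and some $l\le k$;
\item at least $n^{d-1}/k$ boxes are not $(1/k)$-regular;
\item $\rho_N$ is at distance at least $1/k$ from $F_M$.
\end{itemize}
By Proposition \ref{prop:reg} and (\ref{DV}), their union has a rate smaller than $-M$. So it fails to cover $A_N$ for infinitely many $N$. We choose $N_k\uparrow\infty$ and $\omega_{N_k}\in A_{N_k}$ outside this union.

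Along a subsequence, $\rho_N$ converges to some $f^2dz\in F_M$. As the limit is absolutely continuous, $v_N^{r_l}$ converges uniformly to $(f^2)^{r_l}$ for each $l$. By (\ref{keycont}), $\limsup\|v_N-f^2\|_j\le1/l+c\sqrt{r_l}\|f\|^2_{H^1}$. We let $l\to\infty$.
\end{proof}

For $z\in Q_a$, let $\pi_N(z)$ be the proportion of long sites in $B_a$, and $\pi_{N,i}(z)$ the proportion of sites of $B_a$ that belong to $\cC_i$. Note that, uniformly in $i$,
\begin{equation}\label{sizes}
\int_\IT\pi_{N,i}\,dz=(1+o(1))\frac{|\cC_i|}{N^d}\le\frac2i.
\end{equation}
The next statement is deterministic.

\begin{proposition}\label{prop:part}
Consider a tame sequence with profile $f$. There are a subsequence and a partition $(\Omega_i)$ for $f$ such that
\begin{align}
&\limsup_N\pi_N\le\theta(f^2)\quad\mbox{a.e.~on $\IT$,}\label{longs}\\
&\lim_N\pi_{N,i}=\theta(f^2)1_{\Omega_i}\quad\mbox{a.e.~on $\{f<b_*\}$, for every $i$.}\label{cells}
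\end{align}
\end{proposition}

\begin{proof}
We pass to a subsequence such that almost every line parallel to a coordinate axis has the following properties. The function $f$ is absolutely continuous on the line, $v_N$ tends to $f^2$ uniformly on it, and for each $\eta$, once $N$ is large, all cubes that it meets correspond to $\eta$-regular boxes. This is possible by the Borel--Cantelli lemma and a diagonal extraction. Then (\ref{longs}) follows from (R2) and the left-continuity of $\theta$.

Let $\iota_N(z)$ be the smallest $i$ that maximizes $\pi_{N,i}(z)$. Consider a compact segment $J$ of one of the above lines, on which $f<b_*$. Near the values that $f^2$ takes on $J$, the function $\theta$ is uniformly continuous and bounded away from $0$. Let $B$ be a box whose cube meets $J$ at $z$. By (R1) and (R2), one component has proportion $\theta(f^2(z))+o(1)$ in every box of $B^*$, and every other component has proportion $o(1)$ in these boxes, uniformly in $z\in J$. Therefore
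\begin{equation}\label{labels}
\mbox{$\iota_N$ is constant on $J$ for large $N$.}
\end{equation}
In addition, a.e.~on $\{f<b_*\}$,
\begin{equation}\label{dominant}
\pi_{N,\iota_N}\to\theta(f^2)\quad\mbox{and}\quad\max_{i\ne\iota_N}\pi_{N,i}\to0.
\end{equation}

Write $\psi=\psi_f$ and $\psi_{N,i}=\psi\,1\{\iota_N=i\}$. We claim that for $h>0$, $1\le j\le d$ and a.e.~$z$,
\[
\limsup_N\sum_i|\psi_{N,i}(z+he_j)-\psi_{N,i}(z)|^2\le\Big(\int_0^h|\partial_j\psi(z+se_j)|\,ds\Big)^2.
\]
If $\psi>0$ on the segment from $z$ to $z+he_j$, then by (\ref{labels}) the sum eventually equals $|\psi(z+he_j)-\psi(z)|^2$. Otherwise $\psi$ vanishes somewhere on the segment. The sum is at most $(\psi(z)+\psi(z+he_j))^2$, and the claim holds as well.

The sum is bounded by $2u_*$. The reverse Fatou lemma and the triangle inequality give, for all $y\in\IR^d$,
\begin{equation}\label{translate}
\limsup_N\sum_i\|\psi_{N,i}(\cdot+y)-\psi_{N,i}\|_{L^2}^2\le|y|_1^2\,\|\nabla\psi\|_{L^2}^2.
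\end{equation}
Averaging over $y$, again with the reverse Fatou lemma, we get
\begin{equation}\label{mollify}
\limsup_N\sum_i\|\psi_{N,i}^r-\psi_{N,i}\|_{L^2}^2\le d^2r^2\|\nabla\psi\|_{L^2}^2.
\end{equation}
For fixed $r$, the functions $\psi^r_{N,i}$ are uniformly bounded and uniformly Lipschitz. So along a further subsequence each $\psi_{N,i}$ converges, in $L^2$ and a.e. The limits have the form $\psi1_{\Omega_i}$ with disjoint $\Omega_i\subseteq\{\psi>0\}$, and they belong to $H^1$ by (\ref{translate}).

It remains to see that the cells exhaust $\{\psi>0\}$. For $0<\ve<b_*$ put $\theta_\ve=\theta((b_*-\ve)^2)>0$. By (\ref{dominant}) and (\ref{sizes}), uniformly in $i$,
\[
\|\psi_{N,i}\|_{L^1}\le\ve+b_*\,|\{\iota_N=i,\ \psi>\ve\}|\le\ve+\frac{4b_*}{i\,\theta_\ve}+o(1).
\]
Hence $\limsup_N\max_{i>k}\|\psi_{N,i}\|_{L^1}$ tends to $0$ as $k\to\infty$. Moreover,
\[
\sum_{i>k}\|\psi^r_{N,i}\|_{L^2}^2\le(2r)^{-d}\sum_{i>k}\|\psi_{N,i}\|_{L^1}^2\le(2r)^{-d}\,b_*\max_{i>k}\|\psi_{N,i}\|_{L^1}.
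\]
We combine this with (\ref{mollify}), and let $k\to\infty$ and then $r\to0$. We find that $\lim_k\limsup_N\sum_{i>k}\|\psi_{N,i}\|^2_{L^2}=0$. Thus $\sum_i\|\psi1_{\Omega_i}\|_{L^2}^2=\|\psi\|_{L^2}^2$, and $(\Omega_i)$ is a partition for $f$. Almost everywhere on $\Omega_i$ one has $\iota_N=i$ for large $N$, so (\ref{cells}) follows from (\ref{dominant}).
\end{proof}

\noindent\emph{Proof of the upper bounds in Theorem \ref{thm:ld}.} Suppose that the $\limsup$ of the expression in (\ref{lower}) is $-M>-\infty$. Lemma \ref{lem:extract} provides a tame sequence with $|\cC_1|\le\nu N^d$ and $\cD(f)\le M$. By (\ref{cells}), (\ref{sizes}) and Fatou's lemma, the partition of Proposition \ref{prop:part} has $m_i\le\liminf|\cC_i|/N^d\le\nu$ for all $i$. So $f$ is admissible in (\ref{Iminus}), and $I^-_{u,\nu}\le\cD(f)\le M$.

For (\ref{upper}) we argue in the same way. Here all sites of $\cC_1$ are long, so (\ref{longs}) gives $\nu\le\int\theta(f^2)$, and $I^+_{u,\nu}\le\cD(f)\le M$. \hfill$\square$

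\section{The lower bounds}

This section completes the proof of Theorem \ref{thm:ld}. We first tilt the walk towards a smooth profile, and then approximate admissible profiles by smooth ones for which all constraints are strict. We will use the following remark on partitions:
\begin{equation}\label{onecell}
\begin{array}{l}
\mbox{if $\psi_f$ is locally bounded away from $0$ on a connected open set $O$,}\\
\mbox{then $O$ lies in a single cell, up to a null set.}
\end{array}
\end{equation}
Indeed, $1_{\Omega_i}=\psi_f1_{\Omega_i}/\psi_f$ belongs to $H^1_{\rm loc}(O)$ and takes only the values $0$ and $1$, so it is constant on $O$.

Let $g$ be a smooth positive function on $\IT$, and for the moment let $u=\int g^2$ and $t=uN^d$. Let $\phi$ be the multiple of $g(\cdot/N)$ with $\sum\phi^2=t$; the factor tends to $1$. We denote by $\wt P$ the law, up to time $t$, of the chain that jumps from $x$ to a neighbor $y$ at rate $\phi(y)/(2d\,\phi(x))$, started from its reversible distribution $\phi^2/t$.

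\begin{lemma}\label{lem:tilt}
\begin{itemize}
\item[i)] If $\wt P[A_N]\to1$, then $\liminf N^{2-d}\log P[A_N]\ge-\cD(g)$.
\item[ii)] For $\eta>0$, with $\wt P$-probability tending to $1$, $v_N\ge g^2-\eta$ on all of $\IT$.
\item[iii)] If $\limsup\wt P[A_N]>0$, there is a tame sequence $\omega_N\in A_N$ with profile $g$.
\end{itemize}
\end{lemma}

\begin{proof}
With $\Delta$ the generator of the walk,
\[
\frac{d\wt P}{dP}=\frac{\phi(X_0)\phi(X_t)}u\exp\Big\{-\int_0^t\frac{\Delta\phi}\phi(X_s)\,ds\Big\}.
\]
By stationarity, the relative entropy of $\wt P$ with respect to $P$ is $H=\cE(\phi)+O(1)=N^{d-2}(\cD(g)+o(1))$. The classical inequality
\begin{equation}\label{entropy}
P[A]\ge\wt P[A]\exp\big\{-(H+e^{-1})/\wt P[A]\big\},
\end{equation}
used in the same way in \cite{LS}, yields i).

For ii), fix a box $B$ and $\mu>0$. Since $\phi$ is bounded below, the analogue of (\ref{FK}) for $\wt P$ gives
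\[
\log\wt E\big[e^{-\mu|B|v_B}\big]\le\sup\Big\{-\mu\sum_B\phi^2h^2-c\,\cE(h);\ h\ge0,\ \sum\phi^2h^2=t\Big\}.
\]
Let $\ov h$ be the average of $h$ over $\IT_N$. The normalization and the Poincar\'e inequality imply $|\ov h-1|^2\le cN^{2-d}\cE(h)$. The Sobolev inequality on $\IT_N$ and H\"older's inequality imply $\sum_B(h-\ov h)^2\le cL^2\cE(h)$. Together they give $\sum_B|h-1|\le cL^{(d+2)/2}\cE(h)^{1/2}$.

As $h^2\ge1-2|h-1|$, the supremum is at most $-\mu\sum_B\phi^2+c\mu^2L^{d+2}$. Take for $\mu$ a small multiple of $\eta L^{-2}$. Chebyshev's inequality shows that $v_B\le|B|^{-1}\sum_B\phi^2-\eta/2$ has $\wt P$-probability at most $e^{-cL^{d-2}}$. A union bound proves ii).

Since $\int v_N\to u=\int g^2$, it follows from ii) that $\|v_N-g^2\|_{L^1}\le\ve_N$ with $\wt P$-probability tending to $1$, for some $\ve_N\to0$. Intersect $A_N$ with this event. By (\ref{entropy}), Lemma \ref{lem:extract} applies to the intersection, and the resulting profile can only be $g$. This proves iii).
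\end{proof}

The approximation for the lower tail is where (\ref{C1}) is used. We gain room in the constraints by carving a small droplet out of each large cell.

\begin{lemma}\label{lem:approx}
Let $0<u<u_*$, let $f$ be admissible in (\ref{Iminus}), and let $\gamma>0$. There are a smooth positive $g$ and disjoint closed sets $F_1,\dots,F_k$ such that $g$ equals a constant larger than $b_*$ outside $\bigcup_iF_i$, and
\[
\cD(g)\le\cD(f\wedge b_*)+\gamma,\qquad\int_\IT g^2<u,\qquad\int_{F_i}\theta(g^2)<\nu\quad\mbox{for all $i$.}
\]
\end{lemma}

\begin{proof}
Write $\psi=\psi_f$, so that $f\wedge b_*=b_*-\psi$ and $\int(b_*-\psi)^2\le u$.

\smallskip\noindent\emph{Step 1: strict inequalities.} Since $0<u<u_*$, the function $\psi$ is neither identically $0$ nor identically $b_*$. As it belongs to $H^1$, the set $\{0<\psi<b_*\}$ has positive measure. Pick a smooth $\beta\ge0$ with compact support in $(0,b_*)$ and $\int\beta(\psi)>0$. For small $s>0$ put $\psi_s=\psi+s\beta(\psi)$. The sets $\Omega_i$ still form a partition for $b_*-\psi_s$, and $\int(b_*-\psi_s)^2\le u-cs$. By (\ref{C1}), $\theta((b_*-\psi_s)^2)\le\theta(f^2)+c's$ on $\{\psi>0\}$.

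Finitely many $i$ have $m_i>\nu/2$. For each of them, pick a Lebesgue point $z_i\in\Omega_i$ of $\theta(f^2)1_{\Omega_i}$. Let $\Sigma$ be the union of the spheres of small radius $r$ around these points, and set
\[
\zeta=1\wedge r^{-3/2}\,{\rm dist}(\cdot,\Sigma),\qquad s=r^{d+1/4},\qquad f_1=b_*-\zeta\psi_s.
\]
The intersections of the $\Omega_i$ with the components of $\IT\setminus\Sigma$ form a partition for $f_1$.

The cells inside the spheres have mass $O(r^d)$. The part of $\Omega_i$ outside the spheres has mass at most $m_i+c's-cr^d$ if $m_i>\nu/2$, and at most $\nu/2+c's$ otherwise. Further,
\[
\int f_1^2\le u-cs+c'r^{d+1/2},\qquad\int|\nabla\zeta|^2\le cr^{d-5/2}.
\]
For small $r$, therefore, all masses are smaller than $\nu$, $\int f_1^2<u$, and $\cD(f_1)<\cD(f\wedge b_*)+\gamma/2$.

\smallskip\noindent\emph{Step 2: smoothing.} Write $f_1=b_*-\sum_i\psi_i$, where $\psi_i$ is the restriction of $\psi_{f_1}$ to the $i$-th cell. The gradient of $\psi_i$ is the restriction of $\nabla\psi_{f_1}$ to that cell, so the series converges in $H^1$. Dropping its tail, we may assume that there are $k$ cells.

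Let $\Phi_\ve$ be a smooth function that vanishes on $(-\infty,\ve]$, with $0\le\Phi_\ve'\le1$, and $\Phi'_\ve=1$ on $[2\ve,\infty)$. Let $\chi_i$ be the convolution of $\psi_i-\sum_{j\ne i}\psi_j$ with a smooth probability density supported in a ball of radius $\delta$. Set
\[
F_i=\{\chi_i\ge\ve\},\qquad g=b_*+\ve-\sum_i\Phi_\ve(\chi_i).
\]
Since $\chi_i+\chi_j\le0$ for $i\ne j$, the $F_i$ are disjoint. The function $g$ is smooth and positive, and equals $b_*+\ve$ outside $\bigcup_iF_i$. If $\delta\to0$ and then $\ve\to0$, it converges to $f_1$ in $H^1$.

Finally, fix $\ve$ and let $\delta\to0$. Almost every point where $\psi_i=0$ is eventually outside $F_i$. At almost every point where $\psi_i>0$, eventually $g\ge f_1$. By the reverse Fatou lemma, $\limsup\int_{F_i}\theta(g^2)$ is at most the mass of the $i$-th cell, which is smaller than $\nu$.
\end{proof}

\noindent\emph{Proof of the lower bound in (\ref{lower}).} We show that for every $f$ admissible in (\ref{Iminus}),
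\begin{equation}\label{LB}
\liminf_NN^{2-d}\log P\big[|\cC_1|\le\nu N^d\big]\ge-\cD(f\wedge b_*).
\end{equation}
Take $g$ from Lemma \ref{lem:approx}. Since $|\cC_1|$ is non-increasing in time, we may stop the walk at the earlier time $t=N^d\int g^2$. By Lemma \ref{lem:tilt} i), it is enough to prove that $\wt P[|\cC_1|\le\nu N^d]\to1$.

Let $O_i$ be open neighborhoods of the $F_i$, at positive mutual distance. Since $\theta(g^2)$ vanishes outside $\bigcup_iF_i$, there is $\nu'<\nu$ with $\int_{O_i}\theta(g^2)<\nu'$ for all $i$. By (\ref{longs}) and Lemma \ref{lem:tilt} iii), with $\wt P$-probability tending to $1$,
\begin{equation}\label{fewlong}
\int_{O_i}\pi_N\,dz\le\nu'\quad\mbox{for all $i$.}
\end{equation}

Choose $\eta$ so that $g^2\ge u_*+2\eta$ outside $\bigcup_iF_i$, and $K$ as in Lemma \ref{lem:couple}. Consider the boxes $B$ for which $U_B$ is at distance at least $2$ from $\bigcup_iNF_i$. In such a ball the tilted chain has the jump rates of simple random walk, so Lemma \ref{lem:couple} applies with $\cB=\{B\}$. We combine a union bound with Lemma \ref{lem:tilt} ii) and (R3). With $\wt P$-probability tending to $1$, none of these boxes contains a long site unless $U_B$ contains $X_0$ or $X_t$.

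On this event all long sites are within distance $O(L)$ of $\bigcup_iNF_i\cup\{X_0,X_t\}$. Recall that $L=o(N)$. So a component of $\cV_N$ either has $O(L^d)$ sites, or consists of long sites and lies in boxes whose cubes are contained in a single $O_i$. By (\ref{fewlong}) it has at most $(\nu'+o(1))N^d$ sites. Letting $\gamma\to0$ gives (\ref{LB}). \hfill$\square$

\medskip\noindent\emph{Proof of the lower bound in (\ref{upper}).} Let $f$ be admissible in (\ref{Iplus}) and $\gamma>0$. We construct a smooth positive $g$ and a connected open set $O\subseteq\{g<b_*\}$ with
\begin{equation}\label{goal}
\cD(g)\le\cD(f)+\gamma,\qquad\int_\IT g^2=u,\qquad\int_O\theta(g^2)>\nu.
\end{equation}

Take a Lebesgue point $z_0$ of $f^2$ and of $\theta(f^2)$ with $f(z_0)>0$, so that $\theta(f^2(z_0))<1$. Multiply $f$ by a cutoff that vanishes within distance $r$ of $z_0$, equals $1$ beyond distance $2r$, and has gradient $O(1/r)$. This increases $\int\theta(f^2)$ by at least $cr^d$, decreases $\int f^2$ by $O(r^d)$, and increases $\cD$ by at most $o(1)$. Then add a bump supported within distance $r^{5/4}$ of $z_0$, whose squared $L^2$-norm is a large multiple of $r^d$. Its energy is $O(r^{d-5/2})$, and it lowers $\int\theta(f^2)$ by $O(r^{5d/4})$. For small $r$ we obtain $f_1$ with
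\[
\cD(f_1)<\cD(f)+\gamma,\qquad\int f_1^2>u,\qquad\int\theta(f_1^2)>\nu.
\]

After multiplying $f_1$ by a constant slightly smaller than $1$, these inequalities hold with the lower semicontinuous function $\ov\theta$ in place of $\theta$. They are then stable under approximation in $H^1$, so we may assume that $f_1$ is smooth and positive.

Finitely many components of $\{f_1<b_*\}$ together carry an integral of $\theta(f_1^2)$ larger than $\nu$. Join them by finitely many segments. Segments have zero capacity when $d\ge3$, so there is a smooth $\zeta:\IT\to[0,1]$ that equals $1$ near the segments and has arbitrarily small $H^1$-norm. Replace $f_1$ by $(1-\kappa\zeta)f_1$, where $\kappa\in(0,1)$ is fixed with $(1-\kappa)\max f_1<b_*$. Finally, scale the result down so that its squared $L^2$-norm is $u$. This gives (\ref{goal}).

By (\ref{onecell}) and (\ref{cells}), every tame sequence with profile $g$ has a subsequence along which $\liminf|\cC_1|/N^d>\nu$. By Lemma \ref{lem:tilt} iii), $\wt P[|\cC_1|\ge\nu N^d]\to1$. Lemma \ref{lem:tilt} i) now yields the lower bound. \hfill$\square$

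\medskip\noindent\emph{End of the proof of Theorem \ref{thm:ld}.} A profile supported in a ball of volume $1-\nu$ shows that $I^+_{u,\nu}<\infty$. For $u<u_*$, take a smooth $f_0:\IT\to[0,b_*]$ with $\int f_0^2=u$ that equals $b_*$ on the coordinate hyperplanes, and let $k=\lceil\nu^{-1/d}\rceil$. The profile $f_0(k\,\cdot)$ has a partition into cells contained in cubes of side $1/k$. Hence
\begin{equation}\label{grid}
I^-_{u,\nu}\le\lceil\nu^{-1/d}\rceil^2\,\cD(f_0)<\infty.
\end{equation}
Now that the limits are identified, the profiles produced in the proof of the upper bounds are minimizers. A minimizer with zero energy would be the constant $\sqrt u$. It is not admissible in (\ref{Iplus}), and by (\ref{onecell}) it is not admissible in (\ref{Iminus}). So both rates are positive. \hfill$\square$

\section{Secluded droplets}

We now apply the preceding results to the conditioned walk and prove Theorems \ref{thm:drop} and \ref{thm:wulff}. Some comments and open questions close the section. We start with the description of typical configurations.

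\begin{proposition}\label{prop:typical}
Let $0<u<u_*$, $0<\nu<\theta(u)$ and $\ve>0$. Conditionally on $|\cC_1|\le\nu N^d$, with probability tending to $1$, there is a minimizer $f$ of (\ref{Iminus}), with a partition $(\Omega_i)$ of masses at most $\nu$, such that
\[
\|v_N-f^2\|_{L^1}\le\ve\quad\mbox{and}\quad\sup_i\int_{\{f<b_*\}}\big|\pi_{N,i}-\theta(f^2)1_{\Omega_i}\big|\,dz\le\ve.
\]
\end{proposition}

\begin{proof}
Let $A_N$ be the event that $|\cC_1|\le\nu N^d$ and no such minimizer exists. If the claim fails, (\ref{lower}) shows that Lemma \ref{lem:extract} applies to $A_N$ with $M=I^-_{u,\nu}$. As in Section 2, the resulting profile and partition are admissible, so they form a minimizer. By (\ref{cells}), and by (\ref{sizes}) for large $i$, both inequalities hold for large $N$ in the subsequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
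For any admissible $f$ and any partition with masses at most $\nu$, Jensen's inequality gives
\[
\sum_im_i=\int_\IT\ov\theta(f^2)\,dz\ge\check\theta(u)>k\nu.
\]
So at least $k+1$ cells have positive mass, and ${\rm ess\,sup}\,f\ge b_*$ by (\ref{onecell}). If $f$ is a minimizer, (\ref{LB}) and (\ref{lower}) show that $\cD(f\wedge b_*)\ge\cD(f)$. Then $(f-b_*)_+$ is constant, and it vanishes because $\int f^2<u_*$.

Suppose that (\ref{second}) fails for every $c>0$. By a diagonal choice, there are $\ve_N\to0$ such that Lemma \ref{lem:extract} applies to the events $\{|\cC_1|\le\nu N^d,\ |\cC_{k+1}|<\ve_NN^d\}$. The partition of Proposition \ref{prop:part} has at least $k+1$ cells of positive mass. By (\ref{cells}), $k+1$ distinct components then have at least $cN^d$ sites, a contradiction.

The upper bound on $\nu^{2/d}I^-_{u,\nu}$ is (\ref{grid}). For the lower bound, let $\ve=(b_*-\sqrt u)/2$ and $h_i=(\psi_f-\ve)_+1_{\Omega_i}$. The set $\{h_i>0\}$ has measure at most $\nu/\theta((b_*-\ve)^2)$. For small $\nu$, the Sobolev and H\"older inequalities give $\|h_i\|^2_{L^2}\le c\nu^{2/d}\|\nabla h_i\|^2_{L^2}$. Since $(\psi_f-\ve)_+\ge b_*-\ve-f$, summing over $i$ yields
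\[
\ve^2=(b_*-\ve-\sqrt u)^2\le\|(\psi_f-\ve)_+\|_{L^2}^2\le c\nu^{2/d}\cD(f).\qedhere
\]
\end{proof}

We turn to Theorem \ref{thm:wulff}. By Theorem 4.4 of \cite{MJ}, there is $m_0>0$ such that any $E\subseteq\IT$ with $|E|\le m_0$ has perimeter $\Per(E)\ge\sigma(|E|)$, with equality only for balls. Sets with volume in $[m_0,1-m_0]$ have perimeter bounded away from $0$. We can thus fix $0<m_*<m_0\wedge\frac13$ such that for $m\le m_*$,
\begin{equation}\label{iso}
\begin{array}{l}
\mbox{if $m\le|E|\le1-m$, then $\Per(E)\ge\sigma(m)$, with equality}\\
\mbox{only if $E$ or $\IT\setminus E$ is a ball of volume $m$.}
\end{array}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wulff}]
Let $S$ be the boundary of a ball of volume $m$, and $f=b_*e^{-{\rm dist}(\cdot,S)/\lambda}$, where $\lambda$ is chosen so that $\int f^2=u$. As $u\to0$ one has $u\sim u_*\sigma(m)\lambda$, and $2d\,\cD(f)=u/\lambda^2$. The two sides of $S$ form a partition with masses at most $1-m$. Hence
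\begin{equation}\label{limsup}
\limsup_{u\to0}\,2d\,u\,I^-_{u,1-m}\le u_*^2\sigma(m)^2.
\end{equation}

Now let $u$ tend to $0$ along a sequence. Consider minimizers $f$, with cells $\Omega_i$ of mass at most $1-m$, relabeled by decreasing volume. The functions $w_i=(1-f^2/u_*)1_{\Omega_i}$ are polynomials in $\psi_f1_{\Omega_i}$, so they belong to $H^1$. They satisfy
\begin{equation}\label{MM}
\sum_i\|\nabla w_i\|_{L^1}\le\frac2{u_*}\int_\IT f|\nabla f|\,dz\le\frac2{u_*}\sqrt{2d\,u\,\cD(f)}.
\end{equation}
Since $\int f^2=u$, the quantities $\sum_i\|w_i-1_{\Omega_i}\|_{L^1}$, $|\{f\ge b_*\}|$ and $\|\theta(f^2)-1\|_{L^1}$ tend to $0$. By compactness in $BV$, along a subsequence $w_i\to1_{E_i}$ in $L^1$ for each $i$. The sets $E_i$ are disjoint, and $|E_i|\le1-m$.

As $|\Omega_i|\le1/i$, the Sobolev inequality gives $\|w_i\|_{L^1}\le c\,i^{-1/d}\|w_i\|_{W^{1,1}}$. So $\sum_{i>k}\|w_i\|_{L^1}\le ck^{-1/d}$, and the $E_i$ cover $\IT$ up to a null set. By (\ref{MM}), (\ref{limsup}) and the lower semicontinuity of the perimeter, any union $E$ of some of the $E_i$ satisfies
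\begin{equation}\label{chain}
2\,\Per(E)\le\sum_i\Per(E_i)\le\frac2{u_*}\liminf\sqrt{2d\,u\,\cD(f)}\le2\sigma(m).
\end{equation}

Some union has volume in $[m,1-m]$. Indeed, one can take $E_1$ if $|E_1|\ge m$, and otherwise add sets until the volume first reaches $m$. By (\ref{iso}), equality holds throughout (\ref{chain}) for this union. As the sequence of levels was arbitrary, (\ref{tension}) follows.

By (\ref{iso}) and (\ref{chain}), a ball $\IB$ of volume $m$ is a union of sets $E_i$, and no union has volume in $(m,1-m)$. If $\IT\setminus\IB$ contained two non-null sets $E_i$, then adding the smaller one to $\IB$ would produce such a union, because $m<1/3$. So $\IT\setminus\IB=E_1$. If $\IB$ contained two non-null sets, then $\sum_{i\ge2}\Per(E_i)\ge\sum_{i\ge2}\sigma(|E_i|)>\sigma(m)$ by the strict concavity of $\sigma$, contradicting (\ref{chain}). So $\IB=E_2$.

We have shown the following. Given $\delta>0$, if $u$ is small, every minimizer has $|\{f\ge b_*\}|\le\delta$, and has two cells $\Omega,\Omega'$ such that, for some ball $\IB$ of volume $m$,
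\[
\|\theta(f^2)1_\Omega-1_{\IT\setminus\IB}\|_{L^1}\le\delta,\qquad\|\theta(f^2)1_{\Omega'}-1_\IB\|_{L^1}\le\delta.
\]
By Proposition \ref{prop:typical}, with conditional probability tending to $1$, two components of $\cV_N$ then differ from $\IT_N\setminus\IB_N$ and from $\IB_N$, respectively, by at most $4\delta N^d$ sites. All other components together have at most $8\delta N^d$ sites. For small $\delta$ these two components are therefore $\cC_1$ and $\cC_2$, and (\ref{ball}) follows.
\end{proof}

\begin{remark}\label{rem:final}
1) At a level where $\check\theta(u)=\theta(u)$, Theorem \ref{thm:drop} shows that \emph{every} deficit, however small, creates a secluded droplet. Such levels exist as soon as $u_*>G(0,0)$, where $G$ is the Green function of the walk on $\IZ^d$. Indeed, $\theta(v)\le e^{-v/G(0,0)}$. So the lower semicontinuous function $\ov\theta(v)-(1-v/u_*)$ is then negative somewhere, and it attains its minimum at some $u\in(0,u_*)$. At that point $\ov\theta$ has a supporting line. The condition $u_*>G(0,0)$ holds for large $d$ by \cite{SzHigh}. For $d=3$ it is supported by the simulations of \cite{CDPR}, which give $u_*\approx3.15$, whereas $G(0,0)\approx1.52$.

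\smallskip\noindent
2) For random interlacements on $\IZ^d$ there is no constraint on $\int f^2$, and nothing is gained by lowering the level behind a wall. Whether the minimizers of \cite{SzC1} reach the critical level on a set of positive measure appears to depend on how $\theta$ behaves as $v\uparrow u_*$, see \cite{SzC1,SzBub}. Our arguments avoid this issue and do not resolve it. They also leave open the continuity of $\theta$ at $u_*$.

\smallskip\noindent
3) The bound (\ref{MM}) holds for every $\nu$. It suggests that, for small $u$ and small $\nu$, the walls approximate a least-area partition of $\IT$ into cells of volume at most $\nu$, as in Kelvin's foam problem. It would also be interesting to know the regularity of the walls at fixed $u$, and whether $\check\theta=\theta$ on all of $(0,u_*)$.
\end{remark}

\end{document}
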